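\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cls}[1]{\mathsf{#1}}
\newcommand{\AM}{\cls{AM}}
\newcommand{\coAM}{\cls{coAM}}
\newcommand{\NP}{\cls{NP}}
\newcommand{\EXP}{\cls{EXP}}
\newcommand{\QMA}{\cls{QMA}}
\newcommand{\NTIME}{\cls{NTIME}}
\newcommand{\AMTIME}{\cls{AMTIME}}
\newcommand{\QAMTIME}{\cls{QAMTIME}}
\newcommand{\io}{\textnormal{io-}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
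\newcommand{\bits}{\{0,1\}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Prove}{\mathsf{Prove}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\calL}{\mathcal{L}}

\title{An Almost-Polynomial Gap Theorem for Arthur-Merlin Games\\ and Near-Maximum Quantum Circuit Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that either $\EXP$ has Arthur-Merlin protocols running in time $n^{2^{O(\log^* n)}}$, or every language in $\AM\cap\coAM$ has subexponential-size proofs on infinitely many input lengths. The previous bound for the first alternative was $n^{O(\log^2 n)}$ (Shaltiel--Umans, STOC'07). We also prove that quantum Arthur-Merlin time $2^{O(n^2)}$, with $2^{\eps n}$ bits of advice, requires quantum circuits of size $\Omega(2^n/n)$, even when the circuits receive quantum advice. Both results come from a non-interactive form of the recursive Miltersen--Vinodchandran generator. Its random key is short, which allows the resulting proof system to be applied repeatedly to its own verifier.
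\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A theorem of Impagliazzo and Wigderson~\cite{IW01} says that randomness is either extremely powerful or partly dispensable. Either $\EXP=\cls{BPP}$, or $\cls{BPP}$ has deterministic subexponential-time simulations that work on average on infinitely many input lengths. Statements of this kind are called \emph{gap theorems}. Unlike most results in derandomization, they mention only uniform classes, and so they are harder to prove: a failed generator must be turned into an algorithm, and a small circuit is not enough.

For Arthur-Merlin games, the corresponding statement would read as follows.
\begin{quote}
Either $\EXP=\AM$, or every language in $\AM\cap\coAM$ is in nondeterministic subexponential time infinitely often.
\end{quote}
Results from non-uniform hardness~\cite{KvM02,MV05} give this with $\EXP\subset\NP/\poly$ as the first alternative. Gutfreund, Shaltiel, and Ta-Shma~\cite{GST03} proved the first uniform gap theorem for $\AM$, at the ``high end'' where $\cls{E}$ is assumed to be exponentially hard for Arthur-Merlin protocols. Shaltiel and Umans~\cite{SU09} extended it to a wide range of parameters. At the low end, their first alternative is $\EXP\subseteq\AMTIME[n^{O(\log^2 n)}]$, and they left the polynomial case open. The instance-wise tradeoffs of van Melkebeek and Mocelin Sdroievski~\cite{vMS23} use the same generator and inherit its quasipolynomial overhead. Is an overhead of this size really needed?

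The same machinery has another use. Chen, Li, and Liang~\cite{CLL25} applied it to show that exponential-time Arthur-Merlin, with subexponential advice, requires circuits of near-maximum size. Much less is known about \emph{quantum} circuits. Aaronson~\cite{Aar06} proved half-exponential lower bounds for $\cls{PEXP}$ (see~\cite{Yir25} for quantum advice). As far as we know, near-maximum bounds have been available only for classes strong enough to compute acceptance probabilities exactly. The arguments for $\Sigma_2\cls{E}$~\cite{CHR24,Li24} rely on exact evaluation of the circuits, and bounded-error quantum circuits can only be evaluated under a promise.

\subsection{Our Results}

Our main result replaces the exponent $\log^2 n$ by one that grows more slowly than every fixed iterate of the logarithm.

\begin{theorem}[Main Result]\label{thm:gap}
At least one of the following holds.
\begin{enumerate}
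\item $\EXP\subseteq\AMTIME\big[n^{2^{O(\log^* n)}}\big]$.
\item For every $\eps>0$, $\AM\cap\coAM\subseteq\io\NTIME[2^{n^\eps}]$.
\end{enumerate}
\end{theorem}

The simulation in the second alternative uses no advice and is correct on all inputs of infinitely many lengths. For example, it applies to graph nonisomorphism. Theorem~\ref{thm:refuter} gives a version for all of $\AM$. We do \emph{not} reach $\EXP=\AM$ in the first alternative. That statement remains open, and Section~\ref{sec:discussion} explains where the $\log^* n$ comes from.

Theorem~\ref{thm:gap} follows from a statement about Levin's complexity $\Kt$. If Merlin can certify membership in a set that contains all simple strings and misses many others, then he can certify exponential-time computations.

\begin{theorem}\label{thm:core}
Suppose there are $Y\in\AM$ and $\delta>0$ such that, for all large $N$, the set $Y$ contains at most half of $\bits^N$ and contains every $y\in\bits^N$ with $\Kt(y)\le N^\delta$. Then $\EXP\subseteq\AMTIME\big[n^{2^{O(\log^* n)}}\big]$.
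\end{theorem}

\paragraph{A Lower Bound against Quantum Circuits.}
The proof system behind Theorem~\ref{thm:core} only asks Merlin to exhibit members of $Y$. It does not depend on how membership is certified, and it tolerates a promise. This gives an unconditional lower bound.

\begin{theorem}\label{thm:quantum}
There is a constant $\gamma>0$ such that, for every $\eps>0$, some language $A$ has the following properties. Both $A$ and its complement are in $\QAMTIME[2^{O(n^2)}]/_{2^{\eps n}}$. For infinitely many $n$, no quantum circuit with $\gamma 2^n/n$ gates computes $A$ on inputs of length $n$, even with quantum advice.
\end{theorem}

Every function has circuits of size $O(2^n/n)$, so the size bound is optimal up to the constant $\gamma$.

\begin{remark}
If the circuits do not receive quantum advice, then Merlin's message in Theorem~\ref{thm:quantum} can be taken to be classical. See Remark~\ref{rem:classical}.
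\end{remark}

\subsection{Techniques}

As in~\cite{GST03,SU09,vMS23}, we let Merlin \emph{commit} to a long table and then open a few of its entries. Applying such a commitment to a PCP gives a short proof of a long computation, as in Kilian's arguments~\cite{Kil92}. Here, however, Merlin is unbounded, so the commitment must be statistically binding. The new ingredients are a version of this commitment whose key is much shorter than its openings, and a composition argument that exploits this.

\subsubsection{Commitments from a Failed Derandomization}

Suppose that simulating an Arthur-Merlin protocol on all coin sequences of low $\Kt$ complexity fails. The coin sequences on which Merlin can cheat then form a set $Y$ as in Theorem~\ref{thm:core}. Consider a long string $u$ of low complexity. Every output of an extractor on $u$ also has low complexity, and so lies in $Y$. On the other hand, fewer than $2^{2N}$ strings have most of their extractor outputs in $Y$. Thus Merlin can prove that $u$ belongs to a fixed, exponentially large list. A string in this list is determined by $O(N)$ random positions of its encoding under an error-correcting code.

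Miltersen and Vinodchandran~\cite{MV05} use this observation along each axis of a multidimensional table, so that a small random subgrid determines the whole table. It was observed in~\cite{GST03} that the subgrid binds even a dishonest Merlin. The lines of the table may themselves be too long to send. Shaltiel and Umans~\cite{SU09} commit to them recursively and run the extractor on the committed lines. For a table of size $N^k$, their recursion has $O(\log k)$ levels, and its rounds of interaction are then collapsed by repetition.

We follow the same recursion, but arrange that the commitments at \emph{every} level have the same length $\poly(N)$. A union bound over all commitments then lets Arthur choose every test in advance. The result is a scheme with no interaction, a key of length $\poly(N)$, and openings of length $N^{O(\log k)}$.

\subsubsection{Towards Almost-Polynomial Time}

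Applied once, this scheme gives protocols for $\EXP$ that run in time $n^{O(\log n)}$. Once the key is fixed, what remains is a nondeterministic computation with a long witness but a \emph{short} description. The honest witness can be computed in exponential time from the input and the key. Hence it has low $\Kt$ complexity relative to a polynomially larger length $N'$, and the scheme applies again at length $N'$.

Each application replaces the exponent $k$ by $O(\log k)$ and raises the length to a constant power. After $O(\log^* n)$ applications the exponent is constant and the length is $n^{2^{O(\log^* n)}}$. It is essential here that keys are short. A key as long as the openings would give the honest witness too much complexity for the next step.

Proving the acceptance of a verifier is the idea behind PCP composition~\cite{AS98} and recursive arguments~\cite{Val08}. Compressing an encoded history at a polynomially larger length, over and over, is the pattern of the iterative win-win arguments in~\cite{CLORS23,CHR24,RW26}.

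\section{Preliminaries}

Logarithms are to base $2$, and $[L]=\{1,\dots,L\}$. We write $L\in\io\NTIME[t]$ if some language in $\NTIME[t]$ agrees with $L$ on all inputs of infinitely many lengths.

Fix an efficient universal machine $U$. The complexity $\Kt(y)$ is the minimum of $|p|+\lceil\log t\rceil$ over all $p$ and $t$ such that $U(p)$ prints $y$ and halts within $t$ steps. All strings with $\Kt(y)\le m$ can be listed in time $2^{O(m)}$. If a fixed algorithm prints $y$ on input $p$ in time $t$, then $\Kt(y)=O(|p|+\log t)$.

\subsection{Arthur-Merlin Classes}

In an $\AMTIME[t]$ protocol, Arthur sends uniformly random coins, Merlin replies, and Arthur runs a deterministic computation, all in time $t$. Every language in $\AM$ has a protocol with perfect completeness and soundness error $2^{-p(n)}$, for any polynomial $p$~\cite{FGMSZ89}. The class $\AM$ is closed under polynomially bounded existential quantification and under intersection with $\NP$ languages~\cite{BM88}.

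A $\QAMTIME[t]$ protocol~\cite{MW05} is the same, except that Merlin's reply is a quantum state and Arthur's computation is quantum. Completeness is $2/3$ and soundness is $1/3$. In the class with advice, these conditions are required only for the correct classical advice string.

A \emph{quantum circuit with quantum advice} consists of arbitrary two-qubit gates. It acts on the input, on ancillas, and on a state that depends only on the input length. It must output the correct bit with probability at least $2/3$ on every input.

\subsection{Codes, Extractors, and PCPs}

We use a standard family of polynomial-time computable codes $E:\bits^L\to\bits^{L'}$ of relative distance at least $1/3$, where $L'=\poly(L)$ is a power of two. We also use the following extractor.

\begin{theorem}[\cite{GUV09}]\label{thm:ext}
For all $L\ge 2N$ there is a polynomial-time computable map $\Ext:\bits^L\times\bits^{O(\log L)}\to\bits^N$ with the following property. If $u$ has min-entropy at least $2N$ and $y$ is uniform, then $\Ext(u,y)$ is within statistical distance $1/10$ of uniform.
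\end{theorem}

Finally, we need a PCP from which any bit of a function of the witness can be decoded.

\begin{lemma}\label{lem:pcp}
Let $\Phi(z,u)$ be a polynomial-time computable function whose output length depends only on $z$ and $|u|$. There are an integer $a\ge1$, a polynomial-time algorithm $\Enc$, and randomized oracle algorithms $\Test$ and $\Dec$ such that the following holds for all $z$ and all $L\ge\max\{|z|,2\}$.
\begin{itemize}
\item \textbf{Complexity:} $\Enc(z,\cdot)$ maps $\bits^L$ to $\bits^{L^a}$. The algorithms $\Test^\pi(z,L)$ and $\Dec^\pi(z,L,i)$ run in time $\poly(|z|,\log L)$.
\item \textbf{Completeness:} If $\pi=\Enc(z,u)$, then $\Test^\pi$ always accepts and $\Dec^\pi(z,L,i)$ always outputs $\Phi(z,u)_i$.
\item \textbf{Soundness:} If $\Test^\pi$ accepts with probability at least $1/2$, then there is $u\in\bits^L$ such that, for every $i$, $\Dec^\pi(z,L,i)$ outputs $\Phi(z,u)_i$ with probability at least $2/3$.
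\end{itemize}
\end{lemma}

\begin{proof}
Pad the output of $\Phi$ to at least $L$ bits. There is a binary code $\mathsf{LDC}$ with polynomial-time encoding whose message bits can be decoded in polylogarithmic time, with success probability $2/3$, from some constant fraction $\eta$ of errors. The decoder never errs on a codeword. (Concatenate a Reed--Muller code with the Hadamard code; see~\cite{BFLS91,STV01}.)

The set of pairs $\big((z,L),\mathsf{LDC}(\Phi(z,u))\big)$ with $u\in\bits^L$ is in $\NP$. By~\cite{BGHSV05}, it has a PCP of proximity with perfect completeness, proximity parameter $\eta$, soundness error below $1/2$, and verification time $\poly(|z|,\log L)$. Its proofs are computable in polynomial time from $z$ and $u$. Let $\Enc(z,u)$ be the codeword followed by this proof, padded with zeros. Let $\Test$ be the verifier and $\Dec$ the local decoder.
\end{proof}

\section{Succinct Proofs with a Short Key}\label{sec:proofs}

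Throughout this section, $N$ is a sufficiently large integer known to all algorithms, and all constants are absolute. A set $D\subseteq\bits^N$ is \emph{dense} if $|D|\ge2^{N-1}$. One should think of $D$ as the complement of $Y$.

A \emph{verifier} is a deterministic algorithm that receives a key, a statement, and a proof. It either rejects, or accepts and outputs a list of $N$-bit strings, called its \emph{citations}. A proof is \emph{$D$-valid} if it is accepted and none of the citations lies in $D$. The verifier has no access to $D$. In our applications, Merlin will certify the citations separately.

A \emph{statement} is a pair $(z,T)$, where $z$ describes a deterministic machine, possibly with hardwired data. A \emph{witness} for it is a string $w\in\bits^T$ that $z$ accepts within $T$ steps. We prove the following.

\begin{theorem}\label{thm:succinct}
There are a constant $C$, deterministic algorithms $\Gen$ and $\Prove$, and a verifier $\Ver$ such that the following holds. Let $(z,T)$ be a statement with $|z|\le N$ and $N\le T\le 2^N$, and put $k=\log T/\log N$.
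\begin{itemize}
\item \textbf{Complexity:} Keys have length $N^C$, and $\Ver$ runs in time $N^{C(1+\log k)}$. The algorithms $\Gen$ and $\Prove$ run in time $T^C$.
\item \textbf{Completeness:} For every witness $w$ and every key $\sigma$, the proof $\Prove(\sigma,z,T,w)$ is accepted. All of its citations belong to the list $\Gen(z,T,w)$, which does not depend on $\sigma$.
\item \textbf{Soundness:} If there is no witness, then for every dense $D$, all but a $2^{-N}$ fraction of keys admit no $D$-valid proof.
\end{itemize}
\end{theorem}

\subsection{Reading a Committed Table}

\begin{definition}
A \emph{commitment scheme} for length $T$, with commitment length $\kappa$, consists of algorithms $\Com$, $\Open$, $\Gen$ and a verifier $\Chk$. For a key $\sigma$ and a table $g\in\bits^T$, the commitment is $c=\Com(\sigma,g)\in\bits^\kappa$. Statements are triples $(c,x,\beta)$, meaning that entry $x$ of the committed table is the bit $\beta$. We require that, for all $\sigma,g,x$, the verifier accepts the proof $\Open(\sigma,g,x)$ of $(c,x,g[x])$, with all citations in the list $\Gen(g)$.

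A key is \emph{$D$-binding} if there are no $c\in\bits^\kappa$ and $x$ such that both $(c,x,0)$ and $(c,x,1)$ have $D$-valid proofs.
\end{definition}

If commitments are short, then the coins of a PCP verifier can be fixed before the commitment is chosen.

\begin{lemma}\label{lem:read}
Let $\Phi,a,\Enc$ be as in Lemma~\ref{lem:pcp}. Suppose that $|z|\le\poly(N)$ and $\max\{|z|,2\}\le L\le2^{N^2}$. Fix a commitment scheme for a length at least $L^a$, with $\kappa\le\poly(N)$. There is a verifier $\Read$ for statements $(c,i,\beta)$, whose key consists of a key $\sigma$ of the scheme and a further string $\tau$ of length $\poly(N)$, such that the following holds.
\begin{itemize}
\item \textbf{Complexity:} $\Read$ takes time $\poly(N)$, apart from $\poly(N)$ calls to $\Chk$. Its citations are those of these calls.
\item \textbf{Completeness:} If $c$ is the commitment to $\Enc(z,u)$, padded with zeros, then for all $\tau$ and $i$ the statement $(c,i,\Phi(z,u)_i)$ has an accepted proof consisting of honest openings.
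\item \textbf{Soundness:} For every $D$-binding $\sigma$ there is a partial map $c\mapsto u_c\in\bits^L$, depending only on $\sigma$ and $D$, with the following property. For all but a $2^{-3N}$ fraction of $\tau$, whenever $(c,i,\beta)$ has a $D$-valid proof, $u_c$ is defined and $\beta=\Phi(z,u_c)_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M\le\poly(L)$ be the output length of $\Phi$, and let $t=18(\kappa+\lceil\log M\rceil+3N)\le\poly(N)$. The string $\tau$ consists of $t$ coin sequences for $\Test$ and $t$ for $\Dec$. The verifier performs these runs of $\Test(z,L)$ and $\Dec(z,L,i)$. The proof answers each oracle query with a bit and an opening of $c$, which is passed to $\Chk$. The verifier accepts if all openings are accepted, all runs of $\Test$ accept, and more than half of the runs of $\Dec$ output $\beta$. The complexity and completeness claims are immediate.

Let $\sigma$ be $D$-binding. For each $c$, define $\pi_c[x]=1$ if $(c,x,1)$ has a $D$-valid opening, and $\pi_c[x]=0$ otherwise. Every answer in a $D$-valid proof agrees with $\pi_c$. If $\Test^{\pi_c}$ accepts with probability at least $1/2$, let $u_c$ be a string given by Lemma~\ref{lem:pcp}. Otherwise leave $u_c$ undefined.

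If $u_c$ is undefined, then all $t$ tests accept $\pi_c$ with probability at most $2^{-t}$. If it is defined, then for each $i$, Hoeffding's inequality bounds the probability of a wrong majority by $e^{-t/18}$. A union bound over $c$ and $i$ gives failure probability at most $2^\kappa Me^{-t/18}\le2^{-3N}$.
\end{proof}

\subsection{The Recursive Commitment}

For $u\in\bits^L$ with $L\ge2N$, let $\Phi(N,u)$ be the concatenation of $u$, the codeword $E(u)$, and the strings $\Ext(u,y)$ for all seeds $y$. This function is computable in polynomial time. Let $a$ and $\Enc$ be given by Lemma~\ref{lem:pcp}, and abbreviate $\Enc(N,u)$ to $\Enc(u)$. Put
\[
b=2a,\qquad \kappa=(12N)^b,\qquad L_j=(2N)^{2^j},\qquad T_j=L_j^a .
\]
Note that $T_{j+1}=T_j^2=L_j^b$.

\begin{lemma}\label{lem:commit}
There is a constant $C_0$ such that, for every $j\ge0$ with $T_j\le2^{N^2}$, there is a commitment scheme for length $T_j$ with commitment length $\kappa$ and the following properties. The schemes are uniform in $N$ and $j$.
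\begin{itemize}
\item Keys have length at most $jN^{C_0}$, and $\Chk$ runs in time $N^{C_0(j+1)}$.
\item $\Com$, $\Open$, and $\Gen$ run in time $T_j^{C_0}$.
\item For every dense $D$, all but a $j2^{-2N}$ fraction of keys are $D$-binding.
\end{itemize}
\end{lemma}

\begin{proof}
For $j=0$ we have $T_0\le\kappa$. The commitment is the table itself, and there are no citations. Now assume that we have the scheme for $T_j$, which we call the \emph{inner} scheme, and write $L=L_j$. We construct the scheme for $T_{j+1}=L^b$.

\paragraph{Lines.}
View the table as a function $g_0:[L]^b\to\bits$, and encode one coordinate at a time. Suppose that $g_{i-1}$ has been defined on $[L']^{i-1}\times[L]^{b-i+1}$. For $s\in[L']^{i-1}$ and $x'\in[L]^{b-i}$, call the string
\[
u=g_{i-1}(s,\,\cdot\,,x')\in\bits^L
\]
a \emph{line} of the table, and set $g_i(s,s',x')=E(u)[s']$ for every $s'\in[L']$. There are $\poly(L)$ lines in all. The list $\Gen(g_0)$ contains, for every line $u$, all strings $\Ext(u,y)$ and all strings that the inner generator lists for the table $\Enc(u)$.

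\paragraph{Keys and commitments.}
A key consists of four independent parts:
\begin{itemize}
\item a key $\sigma$ for the inner scheme;
\item a string $\tau$ for the verifier $\Read$ of Lemma~\ref{lem:read}, applied to $\Phi$ and the inner scheme;
\item $12N$ uniform elements of $[L']$, which form a set $S$;
\item uniform extractor seeds $y_1,\dots,y_t$, where $t=3(\kappa+3N)$.
\end{itemize}
The commitment $c$ is the restriction of $g_b$ to $S^b$, padded to $\kappa$ bits. We write $c(s)$ for its entry at $s\in S^b$.

\paragraph{Openings.}
To open the position $x=(x_1,\dots,x_b)$, the proof contains an inner commitment $c_s$ for every $i\in[b]$ and every tuple $s\in S^{i-1}$. The honest $c_s$ is the commitment to $\Enc(u)$, where $u$ is the line $g_{i-1}(s,\cdot,x_{i+1},\dots,x_b)$. For each $c_s$, the proof also supplies the following parts of $\Phi(N,u)$, with a $\Read$ proof for each bit:
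\begin{itemize}
\item a bit $v(s)$, claimed to be $u[x_i]$;
\item bits $e(s,s')$ for $s'\in S$, claimed to be $E(u)[s']$;
\item $t$ strings, claimed to be $\Ext(u,y_1),\dots,\Ext(u,y_t)$.
\end{itemize}
The verifier checks all the $\Read$ proofs. It also checks that, for all $i\in[b]$, $s\in S^{i-1}$, and $s'\in S$,
\begin{equation}\label{eq:consistent}
e(s,s')=\begin{cases}v(s,s')&\text{if }i<b,\\ c(s,s')&\text{if }i=b.\end{cases}
\end{equation}
Finally, it checks that $v(\varnothing)$ is the claimed bit $\beta$, where $\varnothing$ is the empty tuple. It cites all the claimed extractor outputs, together with the citations of $\Read$.

For the honest proof, both sides of~\eqref{eq:consistent} equal $g_i(s,s',x_{i+1},\dots,x_b)$, and $v(\varnothing)=g_0(x)$. All citations lie in $\Gen(g_0)$. This proves completeness.

\paragraph{Binding.}
Fix a dense set $D$, and let
\[
\calL=\big\{u\in\bits^L:\ \Pr_y[\Ext(u,y)\in D]<1/4\big\}.
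\]
This set does not depend on the key. We have $|\calL|<2^{2N}$. Otherwise, Theorem~\ref{thm:ext} would show that $\Ext(u,y)\in D$ with probability at least $2/5$ for a uniform $u\in\calL$, contradicting the definition of $\calL$.

Suppose that $\sigma$ is $D$-binding, and let $c'\mapsto u_{c'}$ be the partial map from Lemma~\ref{lem:read}. Each of the following events fails with probability at most $2^{-3N}$.
\begin{enumerate}
\item[(a)] The string $\tau$ satisfies the soundness conclusion of Lemma~\ref{lem:read}.
\item[(b)] For every $c'\in\bits^\kappa$ such that $u_{c'}$ is defined and is not in $\calL$, some $\Ext(u_{c'},y_\nu)$ lies in $D$. Indeed, the map is independent of the seeds, so the failure probability is at most $2^\kappa(3/4)^t\le2^{-3N}$.
\item[(c)] For all distinct $u,u'\in\calL$, the codewords $E(u)$ and $E(u')$ differ somewhere on $S$. Here the failure probability is at most $2^{4N}(2/3)^{12N}\le2^{-3N}$.
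\end{enumerate}

\begin{claim}
If $\sigma$ is $D$-binding and (a), (b), and (c) hold, then the new key is $D$-binding.
\end{claim}
\begin{proof}
Consider a $D$-valid opening of $c$ at $x$. By (a), every $u_{c_s}$ is defined, and all values supplied for $c_s$ are the true values for $u_{c_s}$. The supplied extractor outputs are cited, so they avoid $D$. By (b), $u_{c_s}\in\calL$.

Now compare two $D$-valid openings of $c$ at $x$. We show, by downward induction on $i$, that they have the same string $u_{c_s}$ for every $s\in S^{i-1}$. By~\eqref{eq:consistent}, they have the same bits $e(s,s')$ for all $s'\in S$. For $i=b$ this is because they share $c$. For $i<b$ it is because they have the same bits $v(s,s')$, by the induction hypothesis. Their two strings lie in $\calL$ and have encodings that agree on $S$, so they are equal by (c). At $i=1$ we conclude that the two openings have the same bit $v(\varnothing)$.
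\end{proof}

The fraction of keys that are not $D$-binding is therefore at most $j2^{-2N}+3\cdot2^{-3N}\le(j+1)2^{-2N}$.

\paragraph{Complexity.}
The quantities $\kappa$, $t$, and $\log L$ are bounded by a polynomial in $N$ that does not depend on $j$. Hence, for an absolute constant $C_1$, the key grows by at most $N^{C_1}$ bits, and the verifier takes time $N^{C_1}$ apart from at most $N^{C_1}$ inner calls. Similarly, $\Com$, $\Open$, and $\Gen$ take time $T_{j+1}^{C_1}$, apart from at most $T_{j+1}^{C_1}$ inner calls. Each of those calls costs at most $T_j^{C_0}=T_{j+1}^{C_0/2}$. The stated bounds follow by taking $C_0$ large enough in terms of $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:succinct}]
Let $\Phi_0(z,w)$ be the bit indicating whether $z$ accepts $w$ within $|w|$ steps. Let $a_0$ and $\Enc_0$ be given by Lemma~\ref{lem:pcp} for $\Phi_0$. Take the least $j$ with $T_j\ge T^{a_0}$. Then $j=O(1+\log k)$ and $T_j\le T^{O(1)}\le2^{N^2}$, so Lemma~\ref{lem:commit} applies.

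A key is a pair $(\sigma,\tau)$ for Lemma~\ref{lem:read}, applied to $\Phi_0$ with $L=T$ and this scheme. A proof consists of a commitment $c$ and a $\Read$ proof that the single bit of $\Phi_0$ is $1$. The honest prover commits to the padded table $\Enc_0(z,w)$, and $\Gen(z,T,w)$ is the list for this table. The two lemmas give the complexity bounds and completeness. Except for a fraction $j2^{-2N}+2^{-3N}\le2^{-N}$ of keys, a $D$-valid proof yields a string $u_c$ with $\Phi_0(z,u_c)=1$. Such a string is a witness, which proves soundness.
\end{proof}

\section{The Gap Theorem}

\subsection{Applying the Proof System to Its Own Verifier}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Fix a protocol for $Y$ with perfect completeness and soundness error $2^{-2N}$ on inputs of length $N$. Let $V$ be its verifier, and let $N^e$ bound its time and message lengths. For large $N$, the set $D_N=\bits^N\setminus Y$ is dense. Call a coin sequence $\rho$ \emph{sound} if no $y\in D_N$ has a reply that $V$ accepts with coins $\rho$. By a union bound, $\rho$ is sound with probability at least $1-2^{-N}$.

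Let $A\in\EXP$, and let $x$ be an input of sufficiently large length $n$. (Shorter inputs are handled by a table.) We construct a sequence of statements $(z_j,T_j)$, which depend on $x$ and on Arthur's coins.

\paragraph{Parameters.}
Let $C'$ and $d>e$ be sufficiently large integer constants, chosen in terms of $C$ and $e$. Let $n_0$ be a polynomial in $n$ large enough that $A$ is decided in $2^{n_0/2}$ steps. Define
\[
N_j=n_j^{\lceil2/\delta\rceil},\qquad n_{j+1}=N_j^{d},\qquad
k_0=\Big\lfloor\frac{n_0}{\log N_0}\Big\rfloor,\qquad k_{j+1}=\lceil C'(1+\log k_j)\rceil,\qquad T_j=N_j^{k_j}.
\]
(These $T_j$ are unrelated to those in Section~\ref{sec:proofs}.) We may assume that $\delta\le1$.

Choose a constant $k_\star$ such that $\lceil C'(1+\log k)\rceil\le(\log k)^2<k$ for all $k>k_\star$. Let $J$ be the first index with $k_J\le k_\star$. Two applications of $k\mapsto(\log k)^2$ give at most $\log k$ when $k$ is large, so $J=O(\log^* n)$.

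For every $j\le J$ we have $N_j\le T_j\le2^{n_j}$. The upper bound for $j=0$ is the definition of $k_0$. For $j\ge1$ it follows from $k_j\le n_0\le\sqrt{n_j}$.

\paragraph{The protocol.}
For each $j<J$, Arthur sends a uniform key $\sigma_j$ for Theorem~\ref{thm:succinct} at length $N_j$, and uniform coins $\rho_j$ for $V$ at length $N_j$. He sends all of these at once.

The machine $z_0$ ignores its input and accepts if and only if $x\in A$. The machine $z_{j+1}$ has $z_j,N_j,k_j,\sigma_j,\rho_j$ hardwired. It parses its input as a proof for $(z_j,T_j)$, followed by a sequence of replies for $V$. It runs $\Ver$ on the proof with key $\sigma_j$. It accepts if $\Ver$ accepts and if, for every citation, $V$ accepts the corresponding reply with coins $\rho_j$.

Note that $z_{j+1}$ does not simulate $z_j$ or any earlier machine. It is one fixed program with hardwired data. By the choice of $d$ and $C'$, we have $|z_{j+1}|\le n_{j+1}$, and $z_{j+1}$ runs in time
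\[
N_j^{C'(1+\log k_j)}\le T_{j+1}.
\]
Also $|z_0|\le n_0$. Thus every statement $(z_j,T_j)$ meets the hypotheses of Theorem~\ref{thm:succinct} at length $N_j$.

Merlin replies with a string $w\in\bits^{T_J}$, and Arthur accepts if it is a witness for $(z_J,T_J)$. The total time is polynomial in $T_J\le N_J^{k_\star}$. Since $N_J=n^{2^{O(J)}}$, this is $n^{2^{O(\log^* n)}}$.

\paragraph{Soundness.}
Suppose that $x\notin A$, so that $(z_0,T_0)$ has no witness. Fix the coins with index less than $j$, and suppose that $(z_j,T_j)$ has no witness. With probability at least $1-2\cdot2^{-N_j}$, the coins $\rho_j$ are sound and the key $\sigma_j$ admits no $D_{N_j}$-valid proof for $(z_j,T_j)$. In that case $(z_{j+1},T_{j+1})$ has no witness. Indeed, such a witness would contain an accepted proof, all of whose citations have accepted replies and hence avoid $D_{N_j}$. It follows that Arthur can be convinced with probability at most $2J2^{-n}<1/3$.

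\paragraph{Completeness.}
Suppose that $x\in A$, and fix any choice of Arthur's coins. Let
\[
r_j=(x,\sigma_0,\rho_0,\dots,\sigma_{j-1},\rho_{j-1}),
\]
and note that $|r_j|\le n_j$. Define a single recursive algorithm $W$ as follows. On $r_0$ it outputs $0^{T_0}$. On $r_{j+1}$ it computes $w_j=W(r_j)$, runs $\Prove(\sigma_j,z_j,T_j,w_j)$, and runs $\Ver$ to obtain the citations. It finds a reply to $\rho_j$ for each citation by exhaustive search. It outputs the proof and the replies, padded to length $T_{j+1}$.

We prove by induction that $W(r_j)$ halts within $2^{2n_j}$ steps and outputs a witness for $(z_j,T_j)$. This is clear for $j=0$. Assume that it holds for $j$.

Every string in $\Gen(z_j,T_j,w_j)$ is computed by a fixed algorithm from $r_j$ and its position in the list. The position has $O(n_j)$ bits, and the time is $2^{2n_j}+T_j^{O(1)}=2^{O(n_j)}$. The constants here do not depend on $j$. Hence each such string has $\Kt$ complexity
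\[
O(n_j)\le n_j^2\le N_j^\delta,
\]
and so belongs to $Y$. In particular, all citations of the honest proof belong to $Y$. By perfect completeness, each has a reply that $V$ accepts with coins $\rho_j$. Thus $W(r_{j+1})$ is a witness for $(z_{j+1},T_{j+1})$. Its computation takes time at most
\[
2^{O(n_j)}+T_{j+1}\cdot2^{O(N_j^e)}\le2^{2n_{j+1}},
\]
because $T_{j+1}\le2^{n_{j+1}}$ and $d>e$. This completes the induction. Merlin sends $W(r_J)$, and Arthur accepts.
\end{proof}

\subsection{The Derandomization}

Let $L\in\AM$ and $\eps>0$. Fix a protocol for $L$ that uses $n^k$ coins on inputs of length $n$, with perfect completeness and soundness error $2^{-n-1}$. Put $\delta=\eps/(2k)$ and $n(N)=\lfloor N^{1/k}\rfloor$.

Let $y\in\bits^N$ and $x\in\bits^{n(N)}$. Say that $x$ \emph{survives} $y$ if Merlin has an accepted reply on input $x$ when Arthur's coins are the first $|x|^k$ bits of $y$. Define
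\[
L'=\big\{x:\ x\text{ survives every }y\text{ with }n(|y|)=|x|\text{ and }\Kt(y)\le|y|^\delta\big\}.
\]
By perfect completeness, $L\subseteq L'$. For $|x|=n$, the relevant strings $y$ can be listed in time $2^{O(n^{\eps/2})}$, and a nondeterministic machine can guess a reply for each. Hence $L'\in\NTIME[2^{n^\eps}]$.

\begin{lemma}\label{lem:failure}
Suppose that $X\in\AM$ and that, at every sufficiently large length, $X$ is disjoint from $L$ and intersects $L'$. Then $\EXP\subseteq\AMTIME\big[n^{2^{O(\log^* n)}}\big]$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of strings $y$ that are survived by some $x\in X$ of length $n(|y|)$. The closure properties of $\AM$ give $Y\in\AM$.

Let $N$ be large and put $n=n(N)$. Each $x\in X$ of length $n$ is outside $L$, so it survives at most a $2^{-n-1}$ fraction of $\bits^N$. Thus $Y$ contains at most half of $\bits^N$. Moreover, some $x\in X\cap L'$ has length $n$, and it survives every $y\in\bits^N$ with $\Kt(y)\le N^\delta$. So $Y$ satisfies the hypothesis of Theorem~\ref{thm:core}.
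\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that the second alternative fails for some $L\in\AM\cap\coAM$ and $\eps>0$. Then $L'$ differs from $L$ at every large length. Since $L\subseteq L'$, the set $L'\setminus L$ contains a string of every large length. Apply Lemma~\ref{lem:failure} with $X$ equal to the complement of $L$.
\end{proof}

For general languages in $\AM$ we obtain, as in~\cite{GST03,SU09}, a simulation whose errors are hard to find. A \emph{refuter} for $(L,L')$ is a nondeterministic polynomial-time machine with the following property. For all large $n$, on input $1^n$, it has an accepting path, and every accepting path outputs a string of length $n$ on which $L$ and $L'$ differ.

\begin{theorem}\label{thm:refuter}
Either $\EXP\subseteq\AMTIME\big[n^{2^{O(\log^* n)}}\big]$, or for every $L\in\AM$ and $\eps>0$ there is a language $L'\in\NTIME[2^{n^\eps}]$ such that $L\subseteq L'$ and $(L,L')$ has no refuter.
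\end{theorem}

\begin{proof}
Define $L'$ as above, and suppose that there is a refuter. Let $X\in\NP$ be the set of strings $x$ that it outputs on some accepting path on input $1^{|x|}$. Then Lemma~\ref{lem:failure} applies.
\end{proof}

\section{A Near-Maximum Quantum Circuit Lower Bound}

In this section we prove Theorem~\ref{thm:quantum}. As in~\cite{HLR23,CLL25}, the advice will be a short description of a hard truth table. The protocol that expands this description relies on the fact that, at some larger length, all comparably simple truth tables are easy.

\subsection{Certifying That a Truth Table Is Easy}

\begin{lemma}\label{lem:easy}
There is a constant $\gamma>0$ such that, for all large $n$ and $N=2^n$, there are disjoint sets $Y_n,D_n\subseteq\bits^N$ with the following properties.
\begin{enumerate}
\item $Y_n$ contains the truth table of every function computed by a quantum circuit with quantum advice and at most $\gamma2^n/n$ gates.
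\item $D_n$ is dense.
\item The promise problem with yes-instances $\bigcup_nY_n$ and no-instances $\bigcup_nD_n$ is in promise-$\QMA$.
\item A deterministic algorithm, given $n$, finds a string in $\bits^N\setminus Y_n$ in time $2^{\poly(N)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=\lfloor\gamma N/n\rfloor$. A circuit with $s$ gates touches at most $2s$ wires. We may therefore assume that it acts on the input and on $q=2s+1$ further qubits, whose initial mixed state does not depend on the input.

Describe such a circuit by its wiring and by the entries of its gates, rounded to $O(\log s)$ bits. There are $2^{O(s\log s)}=2^{O(\gamma N)}$ descriptions. By the Solovay--Kitaev theorem, a description $Q$ can be compiled in polynomial time into a circuit $U_Q$ over a fixed finite gate set. We choose the precision so that, for every original circuit, some $U_Q$ has the same acceptance probabilities up to $0.01$ on all initial states. Define
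\[
\val(y)=\max_{Q,\rho}\ \Pr_{x\in\bits^n}\big[U_Q\text{ outputs }y_x\text{ on }(x,\rho)\big],
\]
where $\rho$ ranges over states of $q$ qubits. Put
\[
Y_n=\{y:\val(y)\ge0.65\},\qquad D_n=\{y:\val(y)\le0.6\}.
\]
Item 1 holds because $2/3-0.01>0.65$. For item 3, the witness is $(Q,\rho)$, and the verifier performs the experiment in the definition of $\val$. The constant gap can be amplified in the standard way~\cite{MW05}.

For item 2, fix $Q$. Let $A_x$ be the Hermitian operator such that $\mathrm{tr}(\rho A_x)$ is the probability of output $0$ minus the probability of output $1$ on $(x,\rho)$. Then $\|A_x\|\le1$, and the maximum over $\rho$ in the definition of $\val$ equals
\[
\frac12+\frac1{2N}\,\lambda_{\max}\Big(\sum_x(-1)^{y_x}A_x\Big).
\]
For uniform $y$, the tail bound for matrix Rademacher series~\cite{Tro12} states that this eigenvalue is at least $t$ with probability at most $2^qe^{-t^2/(2N)}$. Take $t=0.2N$ and a union bound over $Q$. We obtain
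\[
\Pr_y[y\notin D_n]\le2^{O(\gamma N)}e^{-0.02N},
\]
which is below $1/2$ when $\gamma$ is small enough.

For item 4, the formula above lets us estimate $\val(y)$ within $0.01$ in time $2^{\poly(N)}$. Output the first $y$ whose estimate is at most $0.62$. Such a $y$ exists because $D_n$ is nonempty, and it is not in $Y_n$.
\end{proof}

\subsection{The Lower Bound}

For large $n$, define
\[
h(n)=\min\big\{\Kt(y):\ y\in\bits^{2^n}\setminus Y_n\big\}.
\]

\begin{lemma}\label{lem:expand}
There are an integer $c\ge1$ and a quantum Arthur-Merlin protocol with the following property. Its input consists of integers $\ell$ and $m$, a program $p$ with $|p|\le m$, an index $i\le2^m$, and a bit $\beta$. Suppose that $\ell$ is large and
\[
\ell\le m\le2^{\ell/3},\qquad h(\ell)>cm.
\]
Then the protocol runs in time $2^{O(\ell^2)}$, and it accepts exactly when $U(p)$ halts within $2^m$ steps and its $i$-th output bit is $\beta$.
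\end{lemma}

\begin{proof}
Put $N=2^\ell$. Let $z$ be a machine that ignores its input and checks the stated condition. Then $|z|\le N$, and $z$ runs in time $T=2^{c_1m}$ for an absolute constant $c_1\ge1$. We have $N\le T\le2^N$.

Arthur sends a key for Theorem~\ref{thm:succinct}. Merlin sends a classical proof for $(z,T)$ and a quantum witness for each citation. Arthur measures the proof and runs $\Ver$. He then runs the verifier from item 3 of Lemma~\ref{lem:easy} on every citation, with its error reduced to $1/100$ divided by the number of citations. He accepts if all checks pass. Since $\log T/\log N\le c_1m$, the time is $N^{O(\log m)}=2^{O(\ell^2)}$.

If the condition is false, then for all but a $2^{-N}$ fraction of keys, every accepted proof cites a string in $D_\ell$. The check of that string passes with probability at most $1/100$, whatever the state of its register.

If the condition is true, then $0^T$ is a witness. Each string in $\Gen(z,T,0^T)$ is computed in time $2^{O(m)}$ from the input of the protocol and a position in the list. Its $\Kt$ complexity is therefore at most $cm$, for an absolute constant $c$. As $h(\ell)>cm$, all these strings lie in $Y_\ell$, and Merlin can certify every citation.
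\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
We may assume that $\eps\le1/4$. Since $\eps$ is arbitrary, it suffices to use $O(2^{\eps n})$ bits of advice.

For infinitely many $n$, we will choose a program $p$ that prints a string in $\bits^{2^n}\setminus Y_n$. This string will be the truth table of $A$ at length $n$. At all other lengths $A$ is empty, which one bit of advice indicates. The lower bound then follows from item 1 of Lemma~\ref{lem:easy}. It remains to choose the programs so that either value of any output bit can be verified. There are three cases.

\paragraph{Case 1: $h(\ell)>2^{\eps\ell}$ for infinitely many $\ell$.}
By item 4 of Lemma~\ref{lem:easy}, there is an integer $a$ such that, for all large $n$, a program $p$ of length $O(\log n)$ prints a string outside $Y_n$ within $2^{2^{an}}$ steps. For each large $\ell$ as in this case, put $n=\lfloor\eps\ell/(2a)\rfloor$ and $m=2^{an}$. Then $\ell\le m\le2^{\eps\ell/2}$ and $cm<h(\ell)$. Hence Lemma~\ref{lem:expand} applies, with running time $2^{O(\ell^2)}=2^{O(n^2)}$. The advice at length $n$ is $(p,\ell)$ for one such $\ell$.

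\paragraph{Case 2: for some constant $K$, $h(n)\le Kn$ for infinitely many $n$.}
At each such length, the advice is a program $p$ that attains $h(n)$. Arthur runs it himself in time $2^{O(n)}$.

\paragraph{Case 3: neither of the above.}
Then $h(n)\le2^{\eps n}$ for all large $n$, and $h(n)/n\to\infty$. Put $B=4c$. We claim that
\[
h(Bn)\ge2c\,h(n)\quad\text{for infinitely many }n.
\]
Otherwise, for some $n_1$ and all $j\ge0$, we would have $h(B^jn_1)\le(B/2)^jh(n_1)$. This contradicts $h(n)/n\to\infty$.

For each large $n$ satisfying the claim, put $\ell=Bn$ and $m=h(n)$, and let $p$ attain $h(n)$. Then $|p|\le m$, and $U(p)$ halts within $2^m$ steps. Moreover, $\ell\le m\le2^{\eps n}\le2^{\ell/3}$ and $h(\ell)>cm$. Hence Lemma~\ref{lem:expand} applies, with running time $2^{O(n^2)}$. The advice is $(p,m)$, which has $O(2^{\eps n})$ bits.
\end{proof}

\begin{remark}\label{rem:classical}
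For circuits without quantum advice, fix $\rho$ to be the all-zero state in the definition of $\val$. The witness in Lemma~\ref{lem:easy} is then only the description $Q$. The rest of the proof is unchanged, and Merlin's whole message is classical.
\end{remark}

\section{Discussion}\label{sec:discussion}

The remaining overhead in Theorem~\ref{thm:gap} has a single source. A key at length $N$ must bind Merlin against a list of $2^{\Theta(N)}$ strings, and our keys accordingly have at least $N$ random bits. The honest opening depends on the key, whereas $Y$ is only known to contain strings of complexity $N^\delta$ at length $N$. Each composition step must therefore move to a polynomially larger length. Reaching polynomial time by this route would require a constant number of steps.

\begin{question}
Does the hypothesis of Theorem~\ref{thm:core} imply $\EXP=\AM$?
\end{question}

Composition also needs the simulation to fail at many lengths. If it fails at only one length, then we have only the bound $N^{O(\log k)}$ of Theorem~\ref{thm:succinct}. This is the situation in the proof of Theorem~\ref{thm:quantum}, and it accounts for the running time $2^{O(n^2)}$.

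\begin{question}
Can the verifier in Theorem~\ref{thm:succinct} run in time $\poly(N)$? This would answer the previous question and reduce the running time in Theorem~\ref{thm:quantum} to $2^{O(n)}$.
\end{question}

Finally, the advice in Theorem~\ref{thm:quantum} selects one hard truth table among many simple candidates. We do not know how to make this selection uniformly when easiness can only be tested under a promise.

\begin{question}
Does quantum Arthur-Merlin exponential time, with polynomial advice, require quantum circuits of exponential size?
\end{question}

\end{document}
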